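\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{exmp}{Example}
\newtheorem{algo}{Algorithm}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal{F}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Nb}{\mathcal{N}_{[\,]}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}

\begin{document}

\title[Covering multivariate distributions by p-boxes]{Covering multivariate distributions by p-boxes: the exact order of bracketing entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A p-box encloses a distribution function between a lower and an upper
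bound. The logarithm of the number of p-boxes of $L_p$-width $\eps$
needed to cover all distribution functions on $[0,1]^d$ is their
bracketing entropy. For $d\ge 2$, it was known only up to powers of
$\log(1/\eps)$. In this paper, we show that it is of order
$\eps^{-1}\log^d(1/\eps)$, for all $d\ge2$ and $1\le p<\infty$. The
covering is assembled from generalized p-boxes, that is, from bounds
on the probabilities of nested sets. The matching lower bound comes
from Riesz products with random signs. These products also give the
exact order of the $L_2$ metric entropy of distribution functions, and
prove the conjectured small ball estimate for the Brownian sheet in
every dimension.
\end{abstract}

\maketitle

\section{Introduction}

Replacing a distribution function by a lower and an upper bound is a
common way of trading precision for simplicity. Risk analysts call
such a pair a p-box~\cite{Ferson03}, and in the theory of empirical
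processes it is called a bracket~\cite{vdVW96}. One may ask how many
pairs of a given width are needed before every distribution lies in
one of them. The logarithm of this number, the bracketing entropy,
measures the information needed to state guaranteed bounds on a
distribution. It also enters the convergence rates of statistical
procedures, for instance in multivariate interval
censoring~\cite{GaoWellner13} and in regression over functions of
bounded variation~\cite{Bibaut19}.

On the line, the bracketing entropy at width $\eps$ is of order
$1/\eps$. In dimension $d\ge2$ a power of $\log(1/\eps)$ appears.
Gao~\cite{Gao13} proved that its exponent is at most $2d-2$, while the
available lower bounds have exponent $3/2$ in the plane and slightly
more than $d-1$ in higher dimensions~\cite{BGL07,BLV08}.

The aim of this study is to find the exponent. We prove that it equals
$d$. The construction for the upper bound resembles an idea of Destercke, Dubois and
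Chojnacki~\cite{DDC08}: bounds on the probabilities of any nested
family of events behave like a p-box on the line, and a more complex
model can be handled through several such families. The lower bound
uses different tools. As a by-product, they yield the conjectured
order of the small ball probability of the Brownian sheet, which
Talagrand~\cite{Talagrand94} obtained in the plane.

Section~\ref{sec:background} recalls the notions involved and the
earlier estimates. Section~\ref{sec:main} establishes the order of the
bracketing entropy. Section~\ref{sec:conseq} turns to the number of
bits needed to store a distribution, to metric entropy and to the
Brownian sheet.

Throughout, $d\ge2$ is fixed and $\eps$ is small enough. The letters
$c$ and $C$ denote positive constants that depend only on $d$ and $p$
and may change from line to line. We write $f\asymp g$ when $cg\le f\le
Cg$. Short proofs follow their statements, and the three longer ones
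are collected in the appendix.

\section{P-boxes, nested sets and entropy}
\label{sec:background}

\subsection{Basic notions}

Let $\F_d$ be the set of functions $F(x)=P(\{y : y\le x\})$, where $P$
is a probability measure on $[0,1]^d$ and points are compared
coordinatewise. Norms $\|\cdot\|_p$ refer to Lebesgue measure.

\begin{defn}
A \emph{bracket} $[\underline F,\overline F]$ is a pair of measurable
functions $\underline F\le\overline F$ on $[0,1]^d$. It \emph{contains}
$F$ if $\underline F\le F\le\overline F$, and its \emph{$L_p$-width} is
$\|\overline F-\underline F\|_p$. We denote by $\Nb(\eps,p)$ the least
number of brackets of $L_p$-width at most $\eps$ such that each
$F\in\F_d$ is contained in one of them. The \emph{bracketing entropy}
of $\F_d$ is $\log\Nb(\eps,p)$.
\end{defn}

A bracket can be shrunk to the lower and upper envelopes of the
distribution functions it contains. These envelopes are non-decreasing
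in each variable and form a multivariate p-box. Counting brackets and
counting p-boxes are therefore the same problem.

We also write $\mathcal N(\eps)$ for the least number of $L_2$ balls of
radius $\eps$ covering $\F_d$. Its logarithm is the \emph{metric
entropy}. Clearly $\mathcal N(\eps)\le\Nb(\eps,2)$.

\subsection{Generalized p-boxes}

A generalized p-box~\cite{DDC08} is given by nested sets
$\emptyset=A_0\subseteq A_1\subseteq A_2\subseteq\dots$ and bounds
$\alpha_i\le P(A_i)\le\beta_i$. We call the differences
$G_i=A_i\setminus A_{i-1}$ its \emph{layers}. By moving a threshold
through the values of the cumulative bounds, Destercke \emph{et al.}
turn a generalized p-box into a random set whose focal sets are unions
of consecutive layers. They also show that probability intervals,
which do not have this form, can be recovered from several generalized
p-boxes built on different orders.

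Orthants are not nested when $d\ge2$, so a multivariate p-box is not a
generalized p-box. Our construction is nevertheless similar. We split
orthants along several chains of nested sets, threshold a cumulative
function on each chain, and store the information layer by layer. No
theorem of~\cite{DDC08} is
needed in the proofs.

\subsection{Earlier estimates}
\label{sec:earlier}

Gao~\cite{Gao13} proved that
$\log\Nb(\eps,p)\le C\eps^{-1}\log^{2d-2}(1/\eps)$ for $1\le p<\infty$.
For $d\ge3$, a better exponent can be extracted from discrepancy
theory. Nikolov~\cite{Nikolov17} showed that $k$ points have
combinatorial discrepancy $O(\log^{d-1/2}k)$ with respect to
axis-parallel boxes. The usual halving argument~\cite{Matousek99} then
approximates any distribution by $O(\eps^{-1}\log^{d-1/2}(1/\eps))$
points, and listing these points gives the exponent $d+1/2$. In the
plane, Wei and Yi~\cite{WeiYi18} found the exact order of the number of
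bits needed to approximate the counts of a point set in all rectangles.
Their lower bound concerns the uniform norm, and does not apply to
brackets whose width is small only on average.

The lower bounds on $\Nb$ that we know of come from metric entropy.
Blei, Gao and Li~\cite{BGL07} proved that
\begin{equation}\label{eq:BGL}
\log\mathcal N(\eps)\le C\eps^{-1}\log^{d-1/2}(1/\eps),
\end{equation}
showed that this is sharp for $d=2$, and related the problem to the
Brownian sheet $W$ on $[0,1]^d$. For the latter, Dunker, K\"uhn,
Lifshits and Linde~\cite{DKLL99} proved that
\begin{equation}\label{eq:DKLL}
-\log\Prob(\|W\|_\infty\le\eps)\le C\eps^{-2}\log^{2d-1}(1/\eps).
\end{equation}
The small ball conjecture for the Brownian sheet asserts that
\eqref{eq:DKLL} is sharp. This is Talagrand's
theorem~\cite{Talagrand94} for $d=2$. For $d\ge3$, the best lower
bounds known to us follow from the work of Bilyk, Lacey and
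Vagharshakyan~\cite{BLV08}. They have exponents $d-1+\delta$ in
\eqref{eq:BGL} and $2d-2+2\delta$ in \eqref{eq:DKLL}, for a small
$\delta=\delta(d)>0$.

\section{The bracketing entropy of distribution functions}
\label{sec:main}

Our main result is the following.

\begin{theorem}\label{thm:main}
For all $d\ge2$ and $1\le p<\infty$,
\[
\log\Nb(\eps,p)\asymp\frac1\eps\log^d\frac1\eps .
\]
\end{theorem}

We first reduce the upper bound to a finite problem, which is solved
with generalized p-boxes. We then build a family of distributions that
no smaller collection of brackets can cover.

\subsection{Connecting brackets with distributions on a grid}

Let $X_M=\{1,\dots,M\}^d$. We call a family $\HH$ of real functions on
$X_M$ an \emph{$\eps$-net} if the distribution function of every
probability on $X_M$ is uniformly within $\eps$ of some $H\in\HH$.

\begin{prop}\label{prop:grid}
If $\HH$ is an $\eps$-net on $X_M$, then
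$\Nb(4\eps+dM^{-1/p},p)\le|\HH|$.
\end{prop}

\begin{proof}[\textbf{Proof of Proposition~\ref{prop:grid}}]
Cut $[0,1]$ into the cells $[0,1/M]$ and $((i-1)/M,i/M]$ for
$2\le i\le M$. Let $j(x)\in X_M$ list the cells containing the
coordinates of $x$, and let $j^-(x)=j(x)-(1,\dots,1)$. Given
$F\in\F_d$, the function $F^M(j)=F(j/M)$ is a distribution function on
$X_M$. Extend $F^M$ and all $H\in\HH$ by $0$ at indices having a zero
coordinate. Then
\[
F^M(j^-(x))\le F(x)\le F^M(j(x)).
\]
These two bounds differ by at most $\sum_{i=1}^dP_i(j_i(x))$, where
$P_i(j)$ is the probability that the $i$th coordinate falls in cell
$j$. Each term has $L_p$ norm
$(M^{-1}\sum_jP_i(j)^p)^{1/p}\le M^{-1/p}$. Hence, if $H$ is within
$\eps$ of $F^M$, the bracket $[H\circ j^--\eps,\,H\circ j+\eps]$
contains $F$ and has width at most $4\eps+dM^{-1/p}$.
\end{proof}

\subsection{Connecting distributions on a grid with generalized p-boxes}
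\label{sec:upper}

Let $M=2^n$, and put
\[
\lambda=n+1,\qquad s=\lambda^{d-1},\qquad b=\lambda^{d-2}.
\]
A \emph{column} $D$ is a product of $d-1$ dyadic intervals of
$\{1,\dots,M\}$. Each point of $\{1,\dots,M\}^{d-1}$ lies in exactly
$s$ columns. Every column carries the nested sets
\[
A_{D,z}=D\times\{1,\dots,z\},\qquad z=0,\dots,M.
\]
Writing $x_1,\dots,x_{d-1}$ in binary, we obtain a family $\D(x)$ of at
most $s$ disjoint columns such that
\begin{equation}\label{eq:chains}
\{y\in X_M: y\le x\}=\bigcup_{D\in\D(x)}A_{D,x_d}.
\end{equation}
This decomposition is standard in range searching and in discrepancy
theory~\cite{Matousek99}.

Algorithm~\ref{alg:code} attaches a generalized p-box to each column.
It uses random samples to build a net, as in Maurey's empirical
method~\cite{Pisier81}. For a sample $S$, we write $S(A)$ for the
number of its points that fall in $A$.

\begin{algo}\label{alg:code}
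The input is a probability $P$ on $X_M$ and an integer $k\ge1$.
\begin{enumerate}
\item Draw a sample $S$ of $k$ independent points from $P$. In each
column, \emph{retain} the sets $A_{D,z}$, $z\ge1$, for which
\[
\lfloor S(A_{D,z})/b\rfloor>\lfloor S(A_{D,z-1})/b\rfloor .
\]
\item Draw a second sample $S'$ of the same size, independently. For
each retained set, let
\[
Y_{D,z}=\frac{kP(A_{D,z})-S'(A_{D,z})}{\sqrt b},
\]
and round it at random to a neighbouring integer $Z_{D,z}$ with mean
$Y_{D,z}$. The roundings are independent given the samples. Put
$Y_{D,0}=Z_{D,0}=0$.
\item Output $S$, $S'$ and the increments of $Z$ across the layers of
retained sets in each column.
\end{enumerate}
\end{algo}

The output determines the retained sets, and gives the probability of
each of them to within $\sqrt b/k$. It thus defines a generalized p-box
in every column. For $D\in\D(x)$, let $z_D$ be the largest retained
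index not exceeding $x_d$, or $0$ if there is none. We estimate the
distribution function by
\begin{equation}\label{eq:H}
H(x)=\frac1k\Big(S'(\{y:y\le x\})+\sqrt b\sum_{D\in\D(x)}Z_{D,z_D}\Big).
\end{equation}
The part of the orthant that the retained sets miss is
\[
E_x=\bigcup_{D\in\D(x)}\big(A_{D,x_d}\setminus A_{D,z_D}\big).
\]

\begin{exmp}
Let $d=3$ and $M=8$, so that $b=4$. For $x=(6,3,5)$, the family $\D(x)$
has four columns, the products of $\{1,\dots,4\}$ or $\{5,6\}$ with
$\{1,2\}$ or $\{3\}$. Suppose that one of them has the following
counts:
\[
\begin{array}{c@{\hspace{8mm}}cccccccc}
z&1&2&3&4&5&6&7&8\\
\hline
S(A_{D,z})&1&3&4&4&7&9&10&13
\end{array}
\]
The thresholds $4$, $8$ and $12$ select the indices $3$, $6$ and $8$.
The layers are $D\times\{1,2,3\}$, $D\times\{4,5,6\}$ and
$D\times\{7,8\}$. Here $z_D=3$, and the column contributes
$D\times\{4,5\}$ to $E_x$.
\end{exmp}

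\begin{prop}\label{prop:net}
For $M=2^n$ and $0<\eps<1$, there is an $\eps$-net $\HH$ on $X_M$ with
$\log|\HH|\le C(n+1)^d/\eps$.
\end{prop}

At most $\lambda k$ sets are retained. Their positions need no
separate description, since they are read from $S$, and each increment
costs a bounded number of bits on average. The output therefore takes
$O(\lambda k)$ bits. The set $E_x$ has probability $O(sb/k)$. Treating
this probability as pure imprecision would lead to the exponent $2d-2$.
In \eqref{eq:H} it is instead estimated by $S'$, and the rounding
errors of different columns cancel. This brings the error down to
$O(\lambda^{d-1}/k)$. The details are in the appendix.

Taking for $M$ the smallest power of $2$ that is at least $(d/\eps)^p$,
Propositions~\ref{prop:grid} and~\ref{prop:net} give
$\log\Nb(5\eps,p)\le C\eps^{-1}\log^d(1/\eps)$. This is the upper bound
in Theorem~\ref{thm:main}.

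\subsection{Riesz products with random signs}
\label{sec:riesz}

Riesz products are the classical tool for lower bounds of this
kind~\cite{Halasz81,Temlyakov95,BLV08}. For $d\ge3$, they are hard to
control when their signs are prescribed. An entropy bound, however,
needs only a large proportion of the sign patterns. We can thus draw
the signs at random and use a second moment computation, as is done for
multiplicative chaos~\cite{Kahane85}.

A dyadic box of $[0,1)^d$ with sides $2^{-r_1},\dots,2^{-r_d}$ has
\emph{shape} $r$ and \emph{level} $r_1+\dots+r_d$. At level $\ell$ there
are $m_\ell=\binom{\ell+d-1}{d-1}\le(\ell+1)^{d-1}$ shapes and
$m_\ell2^\ell$ boxes. Fix a large integer $L$, let $\R$ be the set of
boxes of level $L$, and put
\[
m=m_L,\qquad N=|\R|=m2^L,\qquad \rho^2=\theta\,(L+1)^{2-d}.
\]
The number $\theta\in(0,1/4]$ will be chosen small, depending only on
$d$. Constants written $C$ never depend on $\theta$. Note that
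\begin{equation}\label{eq:rho}
\rho\le\sqrt\theta\qquad\text{and}\qquad\rho^2m\ge\theta L/(d-1)!\,.
\end{equation}

On the four quarters of a dyadic interval $I$, let $\varphi_I$ take the
values $1,1,-1,-1$ and let $\psi_I$ take the values $-1,1,1,-1$. Both
vanish outside $I$. For a box $R$, let $\varphi_R$ and $\psi_R$ be the
tensor products over its sides. For $\sigma,\zeta\in\{-1,1\}^\R$, define
the positive functions
\begin{align*}
\Phi_\sigma&=\prod_{R\in\R}(1+\rho\sigma_R\varphi_R)=1+f_\sigma+u_\sigma,
& f_\sigma&=\rho\sum_{R\in\R}\sigma_R\varphi_R,\\
\Psi_\zeta&=\prod_{R\in\R}(1+\rho\zeta_R\psi_R)=1+g_\zeta+v_\zeta,
& g_\zeta&=\rho\sum_{R\in\R}\zeta_R\psi_R .
\end{align*}
Thus $u_\sigma$ and $v_\zeta$ collect the terms of degree at least two.
For uniform random signs, $\E\Phi_\sigma(x)=\E\Psi_\zeta(x)=1$. Whenever
$\int\Phi_\sigma\le10$, let $F_\sigma\in\F_d$ be the distribution
function of the measure with density $\Phi_\sigma/10$, completed by an
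atom at $(1,\dots,1)$. The functions $\Psi_\zeta$ will serve to test
these distributions, through the bilinear form
\[
B(f,g)=\iint_{y\le x}f(y)\,g(x)\,dy\,dx .
\]

\begin{prop}\label{prop:riesz}
Let $\kappa=8^{-d}$.
\begin{enumerate}
\item[(a)] For $R,R'\in\R$, the value $B(\varphi_R,\psi_{R'})$ is
$\kappa4^{-L}$ if $R=R'$, and $0$ otherwise.
\item[(b)] For uniform random signs and every dyadic box $Q$ of level
$\ell\ge0$,
\[
\int_Q\int_Q\big|\E\,u_\sigma(x)u_\sigma(y)\big|\,dx\,dy
\le C\rho^4\,4^{-\ell}\,2^{(\ell-L)/2}.
\]
The same bound holds for $v_\zeta$.
\end{enumerate}
\end{prop}

\begin{proof}[\textbf{Proof of Proposition~\ref{prop:riesz}}]
(a) The form factors over the coordinates. The primitive of $\varphi_I$
is a tent of height $|I|/2$ supported on $I$, and its integral against
$\psi_I$ is $|I|^2/8$. If $R\ne R'$, the two boxes have the same volume,
so in some coordinate their sides $I,I'$ are disjoint or satisfy
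$I'\subsetneq I$. In both cases the tent is affine on $I'$, and
$\psi_{I'}$ is orthogonal to affine functions.

(b) Let $\nu$ be the number of boxes of $\R$ containing both $x$ and
$y$. Distinct products of signs are orthonormal, so
\[
\big|\E\,u_\sigma(x)u_\sigma(y)\big|
\le\sum_{i\ge2}\binom\nu i\rho^{2i}\le\rho^4\nu^2e^{\rho^2\nu}.
\]
Let $a_i$ be the number of leading binary digits shared by $x_i$ and
$y_i$, and let $j=a_1+\dots+a_d-L$. Then $\nu$ is the number of shapes
$r$ of level $L$ with $r\le a$. If $j<0$, then $\nu=0$. Otherwise $a-r$
is a shape of level $j$, so $\nu\le(\min(j,L)+1)^{d-1}$. By the choice
of $\rho$, this gives
\[
\rho^2\nu\le\theta\,(j+1)\le(j+1)/4 .
\]
Since $e^{1/4}<\sqrt2$, we get
$|\E\,u_\sigma(x)u_\sigma(y)|\le C\rho^42^{j/2}$ in all cases.

Now let $x$ and $y$ be independent and uniform in $Q$. Then
$j=\ell-L+\Gamma_1+\dots+\Gamma_d$, where the $\Gamma_i$ are independent
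and equal $t\ge0$ with probability $2^{-t-1}$. The mean of $2^{j/2}$ is
therefore at most $C2^{(\ell-L)/2}$, which proves the bound. We used
only that $\varphi_R$ is bounded by $1$ and vanishes outside $R$, so the
argument applies to $v_\zeta$ as well.
\end{proof}

\subsection{The lower bound}

Proposition~\ref{prop:riesz} indicates that, for most signs, the two
products act on each other through their linear terms. This leads to
the next statement.

\begin{prop}\label{prop:lower}
There is $c>0$ such that, for all large $L$, every family of at most
$e^{N/100}$ brackets covering $\F_d$ has a member of $L_1$-width at
least $cL2^{-L}$.
\end{prop}

The idea is that one of the brackets must contain $F_\sigma$ for a
large set of sign patterns. By concentration of measure, a random
$\zeta$ is close to one of these patterns, and $-\zeta$ is close to
another. Testing against $\Psi_\zeta$ separates the two corresponding
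distributions. As $\Psi_\zeta$ has mean $1$ at every point, this
separation is a lower bound on the average width of the bracket. The
full proof is in the appendix.

Given $\eps$, let $L$ be the largest integer with $cL2^{-L}>\eps$. Then
$L\asymp\log(1/\eps)$ and $2^L\asymp L/\eps$, so that
$N\asymp\eps^{-1}\log^d(1/\eps)$. Since
$\Nb(\eps,p)\ge\Nb(\eps,1)>e^{N/100}$, the proof of
Theorem~\ref{thm:main} is complete.

\section{Some consequences}
\label{sec:conseq}

\subsection{Storing a distribution}

Suppose that a probability on $X_M$ must be encoded so that the
probability of every axis-parallel box can be recovered to within
$\eps$. The following proposition gives the cost in every dimension.
For $d=2$, it has the order found for point sets by Wei and
Yi~\cite{WeiYi18}.

\begin{prop}\label{prop:bits}
For $M\ge\eps^{-2}$, the least number of bits that suffices in the
worst case is of order $\eps^{-1}\big(\log^d(1/\eps)+\log M\big)$.
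\end{prop}

\begin{proof}[\textbf{Proof of Proposition~\ref{prop:bits}}]
Let $\eps'=2^{-d}\eps/(d+1)$. In each coordinate, store $M$ and the
values at which the marginal distribution function reaches or passes a
new positive multiple of $\eps'$. This takes $O(\eps^{-1}\log M)$ bits.
Rounding each coordinate of $x$ down to a stored value, or to $0$,
changes $F(x)$ by at most $d\eps'$. On the stored values, $F$ is a
distribution function on a grid of side $O(1/\eps)$. By
Proposition~\ref{prop:net}, it can be encoded to within $\eps'$ using
$O(\eps^{-1}\log^d(1/\eps))$ bits. The probability of a box is a signed
sum of $2^d$ values of $F$, which proves the upper bound.

Conversely, an encoding yields an $\eps$-net. By
Proposition~\ref{prop:grid} and Theorem~\ref{thm:main}, it needs
$c\eps^{-1}\log^d(1/\eps)$ bits. Moreover, let
$J=\lfloor1/(3\eps)\rfloor$. The uniform distributions on $J$ points of
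a fixed grid line must all receive different codes, and there are
$\binom MJ\ge M^{J/2}$ of them.
\end{proof}

\subsection{Metric entropy and the Brownian sheet}

The distributions $F_\sigma$ also show that the two upper bounds
\eqref{eq:BGL} and \eqref{eq:DKLL} are sharp. For $d=2$ this is
known~\cite{BGL07,Talagrand94}. We know of no earlier proof for
$d\ge3$.

\begin{theorem}\label{thm:sheet}
For all $d\ge2$,
\[
\log\mathcal N(\eps)\asymp\frac1\eps\log^{d-1/2}\frac1\eps,
\qquad
-\log\Prob(\|W\|_\infty\le\eps)\asymp\frac1{\eps^2}\log^{2d-1}\frac1\eps .
\]
\end{theorem}

Both lower bounds are derived in the appendix from
Proposition~\ref{prop:riesz}. Comparing with Theorem~\ref{thm:main}, we
see that guaranteed bounds on a distribution function cost more
information than an $L_2$ approximation of the same accuracy, by a
factor of order $\sqrt{\log(1/\eps)}$. There is no such gap on the
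line.

\section{Conclusion}

This paper determines how many p-boxes are needed to cover the
distribution functions of $d$ variables. An optimal covering can be
assembled from generalized p-boxes on dyadic columns, provided that
their errors are made to cancel. Table~\ref{tab:summary} places the
results next to the estimates recalled in Section~\ref{sec:earlier}.

\begin{table}[ht]
\centering
\small
\begin{tabular}{lccc}
\hline
& \multicolumn{2}{c}{Earlier bounds} & \\
Quantity & lower & upper & This paper\\
\hline
$\eps\log\Nb(\eps,2)$, $d=2$ & $3/2$ & $2$ & $\mathbf{2}$\\
$\eps\log\Nb(\eps,2)$, $d\ge3$ & $d-1+\delta$ & $d+1/2$ & $\boldsymbol{d}$\\
$\eps\log\mathcal N(\eps)$, $d\ge3$ & $d-1+\delta$ & $d-1/2$ & $\boldsymbol{d-1/2}$\\
$-\eps^2\log\Prob(\|W\|_\infty\le\eps)$, $d\ge3$ & $2d-2+2\delta$ & $2d-1$ & $\boldsymbol{2d-1}$\\
\hline
\end{tabular}
\medskip
\caption{Exponents of $\log(1/\eps)$: summary.}
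\label{tab:summary}
\end{table}

Some questions are left untouched. We have not followed the dependence
of the constants on $d$, which matters in statistical applications.
Also, our Riesz products are controlled only for most choices of signs.
The argument therefore does not prove the deterministic small ball
inequality studied in~\cite{BLV08}, which concerns all coefficients,
and it gives no new lower bound on the star discrepancy of a point set.

\section*{Appendix}

\begin{proof}[\textbf{Proof of Proposition~\ref{prop:net}}]
Fix $P$, with distribution function $F$, and an integer $k\ge1$. We
show that some outcome of Algorithm~\ref{alg:code} is both accurate and
short.

\emph{The first sample.} Each sample point is counted in $s$ columns,
so at most $sk/b=\lambda k$ sets are retained. By the choice of $z_D$,
each column of $\D(x)$ contributes fewer than $b$ sample points to
$E_x$. Hence $S(E_x)<sb$. We claim that, for a large enough integer
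$K=K(d)\ge2$, some sample $S$ satisfies
\begin{equation}\label{eq:Ex}
kP(E_x)\le(K+1)sb\qquad\text{for all }x\in X_M.
\end{equation}

Fix $x$. For $D\in\D(x)$ and an integer $j\ge0$, let $J_{D,j}$ be the
smallest set of the form $A_{D,x_d}\setminus A_{D,z}$ whose probability
is at least $jb/k$, if there is one. These sets do not depend on $S$.
Suppose that \eqref{eq:Ex} fails at $x$. Then
\[
\sum_{D\in\D(x)}\big\lfloor kP(A_{D,x_d}\setminus A_{D,z_D})/b\big\rfloor\ge Ks .
\]
So there are integers $j_D\ge0$ with sum $Ks$ such that the disjoint
union $J=\bigcup_DJ_{D,j_D}$ is contained in $E_x$. This set satisfies
$kP(J)\ge Ksb$ and $S(J)<sb$.

For fixed $(j_D)$, the binomial variable $S(J)$ is then below half its
mean. By the Chernoff bound, this has probability at most
$e^{-Ksb/8}\le e^{-Ks/8}$. There are at most
$\binom{Ks+s}{s}\le(e(K+1))^s$ choices of $(j_D)$, and
$2^{dn}\le2^{ds}$ choices of $x$. Thus \eqref{eq:Ex} fails with
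probability at most $(2^de(K+1)e^{-K/8})^s$, which is less than $1$ for
large $K$. From now on we fix a sample $S$ satisfying \eqref{eq:Ex}.

\emph{Accuracy.} By \eqref{eq:chains} and \eqref{eq:H},
\[
k\big(F(x)-H(x)\big)=\big(kP(E_x)-S'(E_x)\big)
+\sqrt b\sum_{D\in\D(x)}\big(Y_{D,z_D}-Z_{D,z_D}\big).
\]
Note that $sb=\lambda^{2d-3}\ge\lambda^{d-1}$. The first term is a
centred binomial variable of variance at most $(K+1)\lambda^{2d-3}$. By
Bernstein's inequality, its absolute value exceeds $T\lambda^{d-1}$ with
probability at most $2\exp(-T^2\lambda/(2K+2+T))$.

Given $S'$, the sum in the second term has at most $s$ independent
centred summands, each ranging over an interval of length $1$. By
Hoeffding's inequality, the absolute value of the second term exceeds
$T\lambda^{d-1}$ with probability at most $2\exp(-2T^2\lambda)$. There
are fewer than $2^{d\lambda}$ points $x$. So, for a large enough
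$T=T(d)$, we have with probability at least $3/4$
\begin{equation}\label{eq:acc}
\max_x|F(x)-H(x)|\le2T\lambda^{d-1}/k .
\end{equation}

\emph{Length.} For a layer $G$, let $Y(G)$ and $Z(G)$ be the increments
of $Y$ and $Z$ across it. Then $Y(G)=(kP(G)-S'(G))/\sqrt b$, so
$\E\,Y(G)^2\le kP(G)/b$. The layers of one column are disjoint, hence
$\sum_GP(G)\le s$ and $\sum_G\E\,Y(G)^2\le\lambda k$. There are at most
$\lambda k$ layers, and $|Z(G)|\le|Y(G)|+2$. The Cauchy--Schwarz
inequality gives $\E\sum_G|Z(G)|\le3\lambda k$. With probability at
least $1/2$, therefore,
\begin{equation}\label{eq:len}
\sum_G|Z(G)|\le6\lambda k .
\end{equation}
Some outcome satisfies both \eqref{eq:acc} and \eqref{eq:len}.

\emph{Counting.} Let $\HH$ consist of all functions \eqref{eq:H}
obtained from two lists $S,S'$ of $k$ points and from integer
increments satisfying \eqref{eq:len}. This family does not depend on
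$P$. There are at most $2^{2d\lambda k}$ pairs of lists. For each pair,
there are at most
$2^{\lambda k}\binom{7\lambda k}{\lambda k}\le2^{8\lambda k}$ choices of
increments. Taking $k=\lceil2T\lambda^{d-1}/\eps\rceil$ makes $\HH$ an
$\eps$-net with $\log|\HH|\le C\lambda^d/\eps$.
\end{proof}

The two remaining proofs use the following concentration
inequality~\cite[Proposition~2.1.1]{Talagrand95}. If
$A\subseteq\{-1,1\}^N$ is non-empty, $\zeta$ is uniform and
$\operatorname{dist}$ is the Hamming distance, then
\begin{equation}\label{eq:conc}
\Prob\big(\operatorname{dist}(\zeta,A)\ge t\big)\le e^{-t^2/N}/\Prob(A)
\qquad(t\ge0).
\end{equation}

\begin{proof}[\textbf{Proof of Proposition~\ref{prop:lower}}]
Put $\Delta=m2^{-L}=N4^{-L}$. For a bounded function $f$, write
$f(Q)=\int_Qf$. Let $[f]_\ell$ be the Euclidean norm of the vector
$(f(Q))_Q$, where $Q$ runs over the dyadic boxes of level $\ell$.

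\emph{A bound on the bilinear form.} For a dyadic box $Q$, let $Q^-$ be
the product of the left halves of its sides, and $Q^+$ the product of
the right halves. The sets $Q^-\times Q^+$, over all $Q$, partition the
pairs $(y,x)$ with $y_i<x_i$ for every $i$. Hence
$B(f,g)=\sum_Qf(Q^-)g(Q^+)$. The maps $Q\mapsto Q^\pm$ are injective and
raise the level by $d$, so
\begin{equation}\label{eq:CS}
|B(f,g)|\le\sum_{\ell\ge0}[f]_\ell\,[g]_\ell .
\end{equation}

\emph{The linear terms.} Define weights by $\omega_{L-t}=2^{t/2}$ for
$0\le t\le L$, and $\omega_{L+t}=2^{-t/8}$ for $t\ge1$. We shall use
that $m_{L-t}\le m$ and $m_{L+t}\le(t+1)^{d-1}m$.

The functions $\varphi_I$ and $\psi_I$ have mean zero. So
$\varphi_R(Q)$ and $\psi_R(Q)$ vanish unless each side of $Q$ is
strictly contained in the corresponding side of $R$. This never happens
at levels $\ell\le L$. If $Q$ has level $L+t$, it happens for at most
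$(t+1)^{d-1}$ boxes $R$. Summing over $Q$ gives
$[f_\sigma]_{L+t}^2\le\rho^2\Delta\,(t+1)^{3d-3}2^{-t}$, and likewise for
$g_\zeta$. For all signs, therefore,
\begin{equation}\label{eq:lin}
[f_\sigma]_\ell,\ [g_\zeta]_\ell\ \le\
\begin{cases}0&\text{if }\ell\le L,\\
C\rho\sqrt\Delta\,\omega_\ell&\text{if }\ell>L.\end{cases}
\end{equation}

\emph{The remainders.} Summing Proposition~\ref{prop:riesz}(b) over the
boxes of level $\ell$ gives
\[
\E\,[u_\sigma]_\ell^2\le C\rho^4\Delta\,\frac{m_\ell}{m}\,2^{(L-\ell)/2}.
\]
It follows that
$\E\sum_\ell\omega_\ell^{-2}[u_\sigma]_\ell^2\le C\rho^4\Delta$. By
Markov's inequality, there is $C_0=C_0(d)$ such that, with probability
at least $9/10$,
\begin{equation}\label{eq:rem}
[u_\sigma]_\ell\le C_0\rho^2\sqrt\Delta\,\omega_\ell\qquad\text{for all }\ell\ge0.
\end{equation}
The same holds for $v_\zeta$. Call $\sigma$ \emph{good} if it satisfies
\eqref{eq:rem} and $\int\Phi_\sigma\le10$. This has probability at least
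$4/5$. Call $\zeta$ \emph{good} if $v_\zeta$ satisfies \eqref{eq:rem}.

\emph{The coarse levels.} The weights are large at levels far below
$L$, but these levels contain few boxes. For good $\sigma$, the vector
$(u_\sigma(Q))_Q$ at level $L-t$ lies in a ball of radius
$C_0\rho^2\sqrt\Delta\,2^{t/2}$ and of dimension at most $N2^{-t}$. By
the usual volume bound, this ball can be cut into at most
$(1+4^{t+1})^{N2^{-t}}$ pieces whose diameter is at most $4^{-t}$ times
its radius. Choose an absolute constant $t_0$ with
$\sum_{t\ge t_0}2^{-t}\ln(1+4^{t+1})\le1/100$. The good patterns then
fall into at most $e^{N/100}$ classes such that, for $\sigma,\sigma'$ in
the same class,
\begin{equation}\label{eq:class}
[u_\sigma-u_{\sigma'}]_{L-t}\le C_0\rho^2\sqrt\Delta\,2^{-3t/2}
\qquad(t_0\le t\le L).
\end{equation}

Let $\sigma,\sigma'$ be in the same class and let $\zeta$ be good. By
\eqref{eq:CS}, \eqref{eq:lin} and \eqref{eq:rem},
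\[
|B(f_\sigma-f_{\sigma'},v_\zeta)|+|B(u_\sigma-u_{\sigma'},g_\zeta)|
\le C\rho^3\Delta\sum_{\ell>L}\omega_\ell^2\le C\rho^3\Delta .
\]
Using \eqref{eq:class} at the levels $\ell\le L-t_0$ and \eqref{eq:rem}
at the others, we also have
\[
|B(u_\sigma-u_{\sigma'},v_\zeta)|
\le C\rho^4\Delta\Big(\sum_{t\ge t_0}2^{-t}+\sum_{\ell>L-t_0}\omega_\ell^2\Big)
\le C\rho^4\Delta .
\]
By Proposition~\ref{prop:riesz}(a), the remaining term is
\[
B(f_\sigma-f_{\sigma'},g_\zeta)=\kappa\rho^2\Delta\,
\langle\sigma-\sigma',\zeta\rangle/N .
\]
Since $\rho\le\sqrt\theta$, we can fix $\theta=\theta(d)$ so small that
\begin{equation}\label{eq:key}
B(\Phi_\sigma-\Phi_{\sigma'},\Psi_\zeta-1)\ge
\kappa\rho^2\Delta\Big(\frac{\langle\sigma-\sigma',\zeta\rangle}{N}-\frac12\Big).
\end{equation}

\emph{The width of a bracket.} Suppose that at most $e^{N/100}$ brackets
cover $\F_d$. Then there is a set $A$ of good patterns, all in the same
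class, whose distributions $F_\sigma$ lie in one bracket
$[\underline F,\overline F]$, and such that
$\Prob(A)\ge\frac45e^{-N/50}\ge e^{-N/32}$. Let
$w=\overline F-\underline F$, which we may assume integrable. Draw
$\zeta$ uniformly and consider the following events.
\begin{itemize}
\item The pattern $\zeta$ is good. This fails with probability at most
$1/10$.
\item We have $\int w\,(\Psi_\zeta+1)\le20\int w$. The left side has mean
$2\int w$, so this fails with probability at most $1/10$.
\item Both $\zeta$ and $-\zeta$ are within distance $N/4$ of $A$. By
\eqref{eq:conc}, this fails with probability at most $2e^{-N/32}$.
\end{itemize}
For large $L$, some $\zeta$ satisfies all three. Choose
$\sigma,\sigma'\in A$ within distance $N/4$ of $\zeta$ and $-\zeta$
respectively. Then $\langle\sigma-\sigma',\zeta\rangle\ge N$. Since
$|F_\sigma-F_{\sigma'}|\le w$ and $|\Psi_\zeta-1|\le\Psi_\zeta+1$,
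inequality \eqref{eq:key} gives
\[
\frac{\kappa\rho^2\Delta}2\le10\int(F_\sigma-F_{\sigma'})(\Psi_\zeta-1)
\le200\int w .
\]
By \eqref{eq:rho}, $\rho^2\Delta\ge cL2^{-L}$, and the proposition
follows.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:sheet}}]
In view of \eqref{eq:BGL} and \eqref{eq:DKLL}, only the lower bounds
need a proof. We write $|\cdot|$ for the Euclidean norm on
$\mathbb R^\R$.

The functions $2^{L/2}\psi_R$, $R\in\R$, are orthonormal. Indeed, let
$I'\subsetneq I$. On $I'$, the function $\psi_I$ is either constant or
odd about the centre of $I'$, whereas $\psi_{I'}$ is even and has mean
zero.

Let $\chi_R(y)=\int_{x\ge y}\psi_R(x)\,dx$, so that
$B(f,\psi_R)=\int f\chi_R$. This function vanishes outside $R$ and is
bounded by $2^{-L}$. By Proposition~\ref{prop:riesz}(a),
\begin{equation}\label{eq:coef}
B(\Phi_\sigma-1,\psi_R)=\kappa\rho4^{-L}\big(\sigma_R+\eta_R(\sigma)\big),
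\qquad
\eta_R(\sigma)=\frac{4^L}{\kappa\rho}\int u_\sigma\chi_R .
\end{equation}
Proposition~\ref{prop:riesz}(b) with $Q=R$ gives
$\E\,\eta_R(\sigma)^2\le C\rho^2$. Fix $\theta$ so small that this is at
most $1/1000$. By Markov's inequality, the set
\[
A=\Big\{\sigma:\ \int\Phi_\sigma\le10,\ \ |\eta(\sigma)|\le\sqrt N/10\Big\}
\]
has probability at least $4/5$.

\emph{Metric entropy.} A Hamming ball of radius $N/4$ has probability at
most $e^{-N/8}$. So $A$ contains at least $\frac45e^{N/8}$ patterns at
mutual Hamming distances at least $N/4$. For two of them,
$|\sigma-\sigma'|\ge\sqrt N$. Bessel's inequality, \eqref{eq:coef} and
\eqref{eq:rho} then give
\[
\|F_\sigma-F_{\sigma'}\|_2\ge\frac{\kappa\rho2^{-3L/2}}{10}\cdot\frac45\sqrt N
\ge c\sqrt L\,2^{-L}.
\]
Let $L$ be the largest integer for which the right side exceeds
$2\eps$. Then
$\log\mathcal N(\eps)\ge cN\ge c\eps^{-1}\log^{d-1/2}(1/\eps)$.

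\emph{The Brownian sheet.} After reflecting the cube, we may write
$W(y)=\xi(\{x:x\ge y\})$, where $\xi$ is white noise on $[0,1]^d$. The
variables $\gamma_R=2^{L/2}\int\psi_R\,d\xi$ are independent standard
Gaussians. The conditional expectation of $W$ given $\gamma$ is
\[
W_0=2^{L/2}\sum_{R\in\R}\gamma_R\,\chi_R ,
\]
and $W-W_0$ is independent of $W_0$. Anderson's
inequality~\cite{Anderson55} states that a centred Gaussian measure
gives a symmetric convex set at least as much mass as any of its
translates. Hence
$\Prob(\|W\|_\infty\le\eps)\le\Prob(\|W_0\|_\infty\le\eps)$.

For $\sigma\in A$ we have $\|\Phi_\sigma-1\|_1\le11$, so by
\eqref{eq:coef},
\[
11\,\|W_0\|_\infty\ge\int W_0\,(\Phi_\sigma-1)
=\kappa\rho2^{-3L/2}\big\langle\gamma,\sigma+\eta(\sigma)\big\rangle .
\]
Outside an event of probability at most $Ce^{-cN}$, the following three
properties hold:
\[
\sum_R|\gamma_R|\ge0.7N,\qquad|\gamma|\le2\sqrt N,\qquad
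\operatorname{dist}(\operatorname{sign}\gamma,A)\le N/400 .
\]
The first two are Chernoff bounds, since $\E|\gamma_R|=\sqrt{2/\pi}>0.7$
and $\E\gamma_R^2=1$. The third follows from \eqref{eq:conc}. When they
hold, some $\sigma\in A$ satisfies
$|\sigma+\eta(\sigma)-\operatorname{sign}\gamma|\le\sqrt N/5$, and then
$\langle\gamma,\sigma+\eta(\sigma)\rangle\ge0.7N-0.4N=0.3N$. It follows
that
\[
\|W_0\|_\infty\ge c\rho m2^{-L/2}\ge cL^{d/2}2^{-L/2}.
\]
Let $L$ be the largest integer for which the right side exceeds $\eps$.
Then $\Prob(\|W\|_\infty\le\eps)\le Ce^{-cN}$, with
$N\asymp2^LL^{d-1}\asymp\eps^{-2}\log^{2d-1}(1/\eps)$. This completes
the proof.
\end{proof}

\end{document}
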